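\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,dsfont}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\W}{\mathcal W}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\one}{\mathds 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Eq}[1]{Eq.~(\ref{#1})}

\title[Phonon Emission and the Drift Velocity of the Polaron]{Phonon Emission and the Drift Velocity of the Fr\"ohlich Polaron in a weak electric Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the three-dimensional Fr\"ohlich polaron in a slowly varying potential, at arbitrary coupling and without cut-offs, and determine its motion beyond the end of the ground state band. In the macroscopic limit the polaron follows a Hamiltonian flow until its momentum crosses the critical value $P_c$. It then emits, with probability one, a single phonon that takes over the entire momentum, and starts again from rest. In a weak constant field this process repeats and produces the drift velocity $1/P_c$, independently of the field strength. This is the non-perturbative form of the streaming motion proposed by Shockley in 1951.
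\end{abstract}

\maketitle

\section{Introduction and Main Result}

The Fr\"ohlich polaron \cite{Fr} is the basic model of an electron coupled to the optical phonons of a polar crystal. One of the oldest questions about it is how the electron responds to an electric field. The effective mass answers this question for the initial stage of the motion. In this article we determine the later stages, in which the electron loses energy to the crystal.

Let $\mathcal F$ be the bosonic Fock space over $L^2(\R^3)$, with $[a(f),a^*(g)]=\la f,g\ra$ and number operator $\N$. On $\mathcal H:=L^2(\R^3)\otimes\mathcal F$ we consider
\begin{align}
H:=-\Delta_x+\N-a^*(v_x)-a(v_x),\qquad H_\eps:=H+V(\eps x),
\end{align}
where $v_x(y):=v(y-x)$ and $v(y):=\sqrt\alpha\,\pi^{-\frac32}|y|^{-2}$. The coupling constant $\alpha>0$ is arbitrary and fixed. The potential $V$ is smooth with a bounded force $F:=-\nabla V$, and $\eps\to0$. The operator $H$ commutes with the total momentum $P$. We write $H(P)$ for its fibers, $E(P):=\inf\sigma(H(P))$ for the energy-momentum relation and $E_*:=E(0)+1$ for the one-phonon threshold. We use the following known results, which hold for every $\alpha>0$.
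\begin{enumerate}
\item[(P1)] The essential spectrum of $H(P)$ is $[E_*,\infty)$, see \cite{Sp,Mo,LMM}.
\item[(P2)] $E$ is continuous, radial and non-decreasing in $|P|$. As long as $E(P)<E_*$, it is a simple eigenvalue and strictly increasing. The Hessian of $E$ at the origin equals $m_{\mathrm{eff}}^{-1}$ with $0<m_{\mathrm{eff}}<\infty$, and $E(P)\le E(0)+\frac{|P|^2}{2m_{\mathrm{eff}}}$, see \cite{DS,Po}.
\item[(P3)] The critical momentum $P_c:=\sup\{|P|:E(P)<E_*\}$ is finite. This was shown in \cite{Da} for small $\alpha$, and recently by Schmidt \cite{Sc} for all $\alpha$.
\end{enumerate}
The Landau-Pekar formula $\alpha^{-4}m_{\mathrm{eff}}\to m_{\mathrm{LP}}$ as $\alpha\to\infty$, see \cite{LP}, has been established by Brooks and Seiringer \cite{BS} and by Brooks \cite{Br}. The Hamiltonian in these works is unitarily equivalent to $\alpha^{-2}H$ and has the same effective mass.

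Teufel and Spohn \cite{TS} proved that a dressed particle in an isolated ground state band moves, on the scales $X=\eps x$ and $s=\eps t$, according to
\begin{align}
\label{Eq:Hamilton}
\dot X=\nabla E(Q),\qquad \dot Q=F(X).
\end{align}
Their theory applies until $|Q|$ reaches $P_c$. By (P3), in a constant field this happens after a finite macroscopic time. For the subsequent motion, Shockley \cite{Sh} proposed that a weakly coupled electron emits an optical phonon as soon as it can, comes to rest, and is accelerated again. Such streaming motion has been observed in polar crystals \cite{Ko}. At general coupling, the velocity acquired in an electric field was studied by Thornber and Feynman \cite{TF} through an approximate evaluation of the path integral. Rigorous results on dissipative transport concern kinetic limits with vanishing coupling \cite{Er}, weakly coupled lattice particles in thermal reservoirs \cite{DFS}, or classical models \cite{BD}. To our knowledge, none is available for the driven Fr\"ohlich polaron at fixed coupling.

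We will show that the limiting motion is the following. Starting from $(X_0,Q_0)$ with $|Q_0|<P_c$, solve \Eq{Eq:Hamilton}. Whenever $|Q(s)|\to P_c$ as $s\uparrow s_j$, record the position $Y_j:=X(s_j)$ and the momentum $P_j:=Q(s_j-)$ of an emitted phonon, and restart from
\begin{align}
\label{Eq:Reset}
(X(s_j),Q(s_j)):=(Y_j,0).
\end{align}
Since $\nabla E$ and $F$ are bounded, the limits exist and the emission times $s_j$ do not accumulate. If $n(s)$ denotes the number of $s_j\le s$, then $E(Q(s))+V(X(s))+n(s)$ is constant. We call an emission \emph{transversal} if $F(Y_j)\cdot P_j>0$.

We say that an observable $A$ \emph{concentrates} at a point, or on a compact set, $Z$ in a bounded family of vectors $\psi_\eps$, if $\one(\mathrm{dist}(A,Z)>\eta)\psi_\eps\to0$ for every $\eta>0$. For $|P|<P_c$ let $\Psi_P$ be the ground state of $H(P)$. If $\widehat\phi$ is supported in $\{|P|\le P_c\}$, let $J\phi\in\mathcal H$ be the vector with fibers $\widehat\phi(P)\Psi_P$. A polaron accompanied by $n$ free phonons is described by
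\begin{align*}
J_n\Phi:=\int a^*(y_1)\cdots a^*(y_n)\,J\Phi(\,\cdot\,,y_1,\dots,y_n)\,\dd y_1\cdots\dd y_n,\qquad \Phi\in L^2(\R^{3+3n}).
\end{align*}
On $L^2(\R^{3+3n})$ we write $q:=-i\nabla_x$ and $k_j:=-i\nabla_{y_j}$. For $\rho<P_c$, the map $J_n$ is bounded on the subspace $|q|\le\rho$, see Lemma \ref{Lem:Basic}.

\begin{thm}
\label{Th:Main}
Let $\alpha>0$ and $|Q_0|<P_c$, and let $\psi_\eps$ be states in which $\eps x$, $P$ and $H$ concentrate at $X_0$, $Q_0$ and $E(Q_0)$. Let $s\ge0$, and assume that the $n=n(s)$ emissions up to time $s$ are transversal. Then, in the states $e^{-isH_\eps/\eps}\psi_\eps$, the observables $\eps x$, $P$ and $H$ concentrate at
\begin{align*}
X(s),\qquad Q(s)+P_1+\dots+P_n,\qquad E(Q(s))+n.
\end{align*}
If $X(s)\notin\{Y_1,\dots,Y_n\}$, there are furthermore $\rho<P_c$ and states $\Phi_\eps=\one(|q|\le\rho)\Phi_\eps$, in which $\eps x$, $q$, $\eps y_j$ and $k_j$ concentrate at $X(s)$, $Q(s)$, $Y_j$ and $P_j$, such that
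\begin{align}
\label{Eq:Norm}
\lim_{\eps\to0}\big\|e^{-isH_\eps/\eps}\psi_\eps-J_n\Phi_\eps\big\|=0.
\end{align}
\end{thm}

In a constant field every emission is transversal, and we obtain the drift velocity for an arbitrary initial state in the ground state band.

\begin{thm}
\label{Th:Drift}
Let $\alpha>0$ and let $F\in\R^3$ be a unit vector. There is a constant $C$, such that for every state $\psi=J\phi$, every $s>0$ and $t:=s/\eps$
\begin{align*}
\lim_{\eps\to0}\left\|\one\!\left(\Big|\frac xt-\frac{F}{P_c}\Big|>\frac Cs\right)e^{-it(H-\eps F\cdot x)}\psi\right\|=0.
\end{align*}
\end{thm}

Thus the drift speed, defined by taking first $\eps\to0$ and then $\eps t\to\infty$, equals $1/P_c$. In particular it does not vanish with the field. By (P2) we have $1/P_c\le(2m_{\mathrm{eff}})^{-\frac12}$, and the lower bound on the mass in \cite{Br} shows that the drift speed is at most $(2m_{\mathrm{LP}})^{-\frac12}\alpha^{-2}(1+o(1))$ at strong coupling. We do not obtain a rate of convergence, and we make no claim about the limit $t\to\infty$ at fixed $\eps$.\\

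\textbf{Proof strategy of Theorem \ref{Th:Main}.} Between two emissions the band is isolated and the motion is adiabatic. At an emission time the gap closes and the eigenvalue disappears. Eigenvalues entering the continuum have been studied for one-particle operators with a prescribed time dependence \cite{PD,CJKN}. Here we have to identify the outgoing state of a quantum field, and do so precisely enough to iterate.

An unbound state with energy $E_*$ consists of a polaron at rest and one phonon, which suggests \Eq{Eq:Reset}. The conservation laws, however, allow two other scenarios. The polaron could drag the phonon along, or it could remain attached to the phonon and stop, while the phonon absorbs the momentum supplied by the field. Something similar to the latter does occur in dimensions one and two, where the band extends to all momenta \cite{Sp}.

We study the amplitude $\varphi(x,y)$ for finding a slow polaron at $x$ and a phonon at $y$. It satisfies a one-particle Schr\"odinger equation in $x$, with a source $g$ localized at $x\approx y$. In order to exclude the first scenario, we show that $H(P)$ has no eigenvalues near $E_*$ for $|P|$ slightly above $P_c$. Hence $g$ is small on average, and the phonon does not move. In order to exclude the second one we need much more, namely that $\|g(t)\|^2$ is integrable over times of order $\eps^{-1}$, uniformly in $\eps$. This rests on the Hardy-type inequality
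\begin{align}
\label{Eq:Hardy}
H(P)-E_*\ge\big(|P|^2-P_c^2\big)\,|\Omega\ra\la\Omega|\qquad\text{for }|P|\ge P_c,
\end{align}
where $\Omega$ is the vacuum, which rules out a threshold resonance as soon as the field has pushed the total momentum beyond $P_c$. Finally, the source oscillates slowly, and the three-dimensional density of states vanishes at the threshold. Therefore $g$ does not radiate at any macroscopic time after the emission, and the polaron leaves on the trajectory starting from rest.\\

\textbf{Outline.} Section \ref{Sec:Def} fixes the notation and treats the motion between emissions. In Section \ref{Sec:Amplitude} we construct the amplitude $\varphi$ and state Theorem \ref{Th:Emission}, which describes a single emission. The main results are deduced from it in Section \ref{Sec:Proof}. The remaining Sections establish Theorem \ref{Th:Emission}. We analyse the fibers near the threshold in Section \ref{Sec:Threshold}, derive local decay estimates in the external field in Section \ref{Sec:Decay}, and combine them in Section \ref{Sec:Passage}. Standard properties of $H$ are verified in Appendix \ref{App}.

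\section{Definitions and Semi-Classical Motion}
\label{Sec:Def}

\subsection{The Fiber Hamiltonians}
The Lee-Low-Pines transformation \cite{LLP} identifies $\mathcal H$ with $L^2(\R^3_P;\mathcal F)$. In this representation $x=i\nabla_P$, the electron momentum is $p=P-\mathcal P$ with the field momentum $\mathcal P$, and
\begin{align*}
H(P)=(P-\mathcal P)^2+\N-a^*(v)-a(v),\qquad \widehat v(k)=\frac{\sqrt\alpha}{\sqrt2\,\pi|k|}.
\end{align*}
We write $a_k$ for the annihilation operator at momentum $k$, $u^{(n)}$ for the components of $u\in\mathcal F$ in momentum space, and $|u|$ for the vector with components $|u^{(n)}|$. Let $\|u\|_{\mathcal Q}^2:=\la u,(p^2+\N+1)u\ra$ and $\la z\ra:=(1+|z|^2)^{\frac12}$. The proof of the following Lemma is given in Appendix \ref{App}.

\begin{lem}
\label{Lem:Basic}
\begin{enumerate}
\item[(i)] For large $C$, the forms of $H+C$ and $H(P)+C$ are equivalent to $\|\cdot\|_{\mathcal Q}^2$, uniformly in $P$. The forms with $\widehat v$ replaced by $\widehat v^\Lambda:=e^{-|k|^2/\Lambda^2}\widehat v$ converge to them as $\Lambda\to\infty$, uniformly on the unit ball of $\|\cdot\|_{\mathcal Q}$.
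\item[(ii)] For bounded $V$, a bounded interval $I$ and $j\in\mathbb N$, the operators $\la p\ra\N^j\one_I(H_\eps)$ and $\la p\ra\N^j\one_I(H(P))$ are bounded, uniformly in $\eps$ and $P$.
\item[(iii)] If $u=\one_I(H(P))u$ for a bounded interval $I$, then for almost every $k$
\begin{align}
\label{Eq:Pull}
a_kH(P)u=\big(H(P-k)+1\big)a_ku-\widehat v(k)u.
\end{align}
\item[(iv)] We have $\la|u|,H(P)|u|\ra\le\la u,H(P)u\ra$, and every eigenvector $u=|u|$ of $H(P)$ satisfies $u^{(0)}>0$.
\item[(v)] $H_\eps$ is essentially self-adjoint on the elements of $D(H)$ with compact support in $x$.
\end{enumerate}
\end{lem}

By (iv) we can choose $\Psi_P=|\Psi_P|$, and then $\Psi_P^{(0)}>0$. The domain of $H(P)$ does not depend on $P$. Analytic perturbation theory shows that $E(P)$ and $\Psi_P$ are smooth for $|P|<P_c$, the latter in the norm $\|\cdot\|_{\mathcal Q}$, and that $\nabla E(P)=\la\Psi_P,2p\Psi_P\ra$.

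\subsection{Conventions and Definitions}
Let $\mathcal C$ be the class of smooth real functions on $\R^3$ that are constant outside a compact set. We assume from now on that $V\in\mathcal C$, and remove this assumption in Section \ref{Sec:Proof}. We set
\begin{align*}
X:=\eps x,\qquad K:=H-E_*,\qquad K_\eps:=K+V(X).
\end{align*}
A state is a unit vector. Since global phases play no role, we use $K_\eps$ as the generator and may add constants to $V$. All Hilbert spaces may be tensored with an auxiliary separable Hilbert space, on which the operators act trivially. It will hold the phonons emitted earlier. Compactness always refers to the fiber operators without this factor, and the resulting norm inequalities extend to the tensor product by expanding in a basis.

An operator-valued function $A(P)$ satisfies $e^{-i\kappa\cdot X}A(P)e^{i\kappa\cdot X}=A(P+\eps\kappa)$. Expanding $\theta\in\mathcal C$ in plane waves, we obtain for $A\in C^2_b$
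\begin{align}
\label{Eq:Commutator}
[\theta(X),A]=i\eps\nabla\theta(X)\cdot\nabla A+O(\eps^2),
\end{align}
and $\|[\theta(X),A]\|\to0$ if $A$ is merely continuous with compact support.

A \emph{solution with energy $\mu$} is a family $\psi(s)=e^{-isK_\eps/\eps}\psi_\eps$ of states such that $\psi_\eps=\one(|K_\eps-\mu|\le\eta_\eps)\psi_\eps$ for some $\eta_\eps\to0$. Suppose that $X$ and $K$ concentrate at $X_0$ and $\lambda$ in a family of states $\psi_\eps$. Then $(K_\eps-\mu)\one(|K-\lambda|\le1)\psi_\eps\to0$ for $\mu:=\lambda+V(X_0)$, so $\psi_\eps$ differs by $o(1)$ from the initial value of a solution. By Lemma \ref{Lem:Basic}, $\la p\ra\N^j\psi(s)$ is bounded for every solution. We will use without further comment that $\N^{\frac12}w_\eps\to0$ if $w_\eps\to0$ and $\N w_\eps$ is bounded. Error terms that are bounded and tend to zero for each $s$ are integrated by dominated convergence.

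\begin{lem}
\label{Lem:Speed}
Let $\psi(s)$ be a solution with energy $\mu$. There are constants $c,C$, depending only on $\alpha$, $\mu$ and $V$, such that the following holds.
\begin{enumerate}
\item[(i)] $\|b(X)p\psi(s)\|\le c\|b(X)\psi(s)\|+o(1)$ for $b\in C_b^\infty(\R^3)$.
\item[(ii)] If $X$ concentrates on $Z$ in $\psi(s)$, then $K$ concentrates on $\mu-V(Z)$.
\item[(iii)] If $X$ and $P$ concentrate at $X_0$ and $P_0$ in $\psi(0)$, then in $\psi(s)$, $s>0$, they concentrate on $\{|X-X_0|\le Cs\}$ and $\{|P-P_0-sF(X_0)|\le Cs^2\}$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $(K_\eps-\mu)b(X)\psi\to0$, which implies (i) by Lemma \ref{Lem:Basic}. With $b=(\mu-V-z)^{-1}$ and $z\notin\R$, it also gives $(K-z)^{-1}\psi-(\mu-V(X)-z)^{-1}\psi\to0$. By density, $f(K)\psi-f(\mu-V(X))\psi\to0$ for all $f\in C_0(\R)$, which proves (ii).

For (iii), let $\nu$ be a unit vector and $\Theta(t):=\int_{-\infty}^tb^2$ with a real $b\in C_c^\infty((0,\infty))$. By (i),
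\begin{align*}
\frac{\dd}{\dd s}\big\la\psi,\Theta\big(\nu\cdot(X-X_0)-2cs\big)\psi\big\ra=2\,\mathrm{Re}\la b\psi,b\,\nu\cdot p\psi\ra-2c\|b\psi\|^2\le o(1).
\end{align*}
The expectation tends to zero at $s=0$, hence for all $s>0$. Varying $b$ and $\nu$ proves the claim on $X$. Next fix $s'>0$ and $\beta>\max\{\nu\cdot F(X):|X-X_0|\le2cs'\}$. For $s\le s'$, \Eq{Eq:Commutator} and the concentration of $X$ give
\begin{align*}
\frac{\dd}{\dd s}\big\la\psi,\Theta\big(\nu\cdot(P-P_0)-\beta s\big)\psi\big\ra=\big\la b\psi,(\nu\cdot F(X)-\beta)b\psi\big\ra+O(\eps)\le o(1).
\end{align*}
Since $F$ is Lipschitz continuous, this proves the claim on $P$ at time $s'$.
\end{proof}

\subsection{The Motion between two Emissions}
The next Lemma is a version of the adiabatic result in \cite{TS}. We include a short proof in the form that we need. Let us fix $\varrho\in\mathcal C$ that is bounded from above and below by positive multiples of $\min\{|z|^2,1\}$.

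\begin{lem}
\label{Lem:Adiabatic}
Let $\psi(s)$ be a solution whose initial value is as in Theorem \ref{Th:Main}. Then the conclusions of Theorem \ref{Th:Main} hold for $s<s_1$.
\end{lem}
\begin{proof}
Fix $S<s_1$. On a compact neighbourhood of $Q([0,S])$, the eigenvalue $E(P)$ is isolated by a gap $\gamma>0$. Let $\xi$ be smooth, supported in this neighbourhood and equal to one near $Q([0,S])$, and set $\Pi(P):=\xi(P)|\Psi_P\ra\la\Psi_P|$. Suppose that $X$ and $P$ concentrate at $X(s')$ and $Q(s')$ at some time $s'\le S$. By Lemma \ref{Lem:Speed} there is a $\sigma>0$, independent of $s'$, such that for $s'\le s\le s'+\sigma$ the momentum concentrates on a set where $\xi=1$, and $H-E(P)$ concentrates on $[0,\frac\gamma2]$. Hence $\psi(s)=\Pi\psi(s)+o(1)$. Let
\begin{align*}
d(s):=\big\la\psi(s),\big[\varrho(X-X(s))+\varrho(P-Q(s))\big]\psi(s)\big\ra.
\end{align*}
Up to an error $O(\eps)$, its derivative is the real part of
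\begin{align*}
\big\la\nabla\varrho(X-X(s))\psi,\big(2p-\nabla E(Q(s))\big)\psi\big\ra+\big\la\nabla\varrho(P-Q(s))\psi,\big(F(X)-F(X(s))\big)\psi\big\ra.
\end{align*}
In the first term we replace $\psi$ by $\Pi\psi$ on both sides, commute $\Pi$ with the function of $X$, and use $\Pi\,2p\,\Pi=\nabla E(P)\Pi^2$. The total error is $o(1)$. Since $|\nabla\varrho|^2\le C\varrho$, the Cauchy-Schwarz inequality gives $d'\le Cd+o(1)$. Thus $d(s)\to0$ by Gronwall's inequality, and finitely many such steps cover $[0,S]$. The concentration of $H$ follows from Lemma \ref{Lem:Speed}. \Eq{Eq:Norm} holds with $\Phi_\eps$ the normalization of $\xi(q)J^*\psi(s)$.
\end{proof}

Next we show that a phonon at a macroscopic distance does not affect the motion. For $\psi'\in\mathcal H\otimes L^2(\R^3_y)$ let $I\psi':=\int a^*(y)\psi'(y)\dd y$, so that $\|I\psi'\|\le\|(\N+1)^{\frac12}\psi'\|$. We write $Y:=\eps y$ and $k:=-i\nabla_y$.

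\begin{lem}
\label{Lem:Decoupling}
Let $\psi'(s)$ be a solution in $\mathcal H\otimes L^2(\R^3)$, in which $Y$ and $k$ concentrate at $Y_*$ and $P_*\neq0$. Assume that for $0\le s\le S$, $X$ concentrates at a point $X(s)\ne Y_*$ depending continuously on $s$. Then
\begin{align*}
e^{-iSK_\eps/\eps}I\psi'(0)=e^{-iS/\eps}I\psi'(S)+o(1).
\end{align*}
\end{lem}
\begin{proof}
Choose $\theta_1,\theta_2\in C_c^\infty$ with disjoint supports, equal to one near $X([0,S])$ and near $Y_*$ respectively. Choose a real radial $\zeta\in C_c^\infty(\R^3\setminus\{0\})$ equal to one near $P_*$. For $w:=\theta_1(X)\theta_2(Y)\psi'$ we have $I\zeta(k)w=I\psi'+o(1)$. The commutation relations give
\begin{align*}
(K_\eps-1-i\eps\partial_s)I\zeta(k)w=I\zeta(k)\theta_2(Y)[p^2,\theta_1(X)]\psi'-\int\big(\zeta(k)v\big)(y-x)\,w(y)\dd y.
\end{align*}
The first term is $o(\eps)$ by Lemma \ref{Lem:Speed}(i). The second one is $O(\eps^2)$, since $\zeta(k)v$ is a Schwartz function and $|x-y|\ge c/\eps$ on the support of $w$. Duhamel's formula yields the claim.
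\end{proof}

\section{Construction of the Emission Amplitude}
\label{Sec:Amplitude}

By (P2) we can fix $0<q_0<P_c/8$ such that $\nabla^2E(q)>0$ and $E(q)\le E(0)+\frac12$ for $|q|\le4q_0$. We further fix smooth radial functions $\E$, $\chi$ and $\zeta$ with the following properties. The function $\E\in\mathcal C$ is positive for $q\ne0$ and equals $E(q)-E(0)$ for $|q|\le3q_0$. The function $0\le\chi\le1$ equals one for $|q|\le q_0$ and vanishes for $|q|\ge2q_0$. The real function $\zeta\in C_c^\infty(\R^3\setminus\{0\})$ equals one for $||k|-P_c|\le4q_0$.

We identify $L^2(\R^3_x\times\R^3_y)$ with $L^2(\R^3_P;L^2(\R^3_k))$ by means of the total momentum $P=q+k$. Then $x=i\nabla_P$, and the relative position is $r:=y-x=i\nabla_k$. Both in the fibers and on the full space we use the norms
\begin{align*}
\|\varphi\|_\pm:=\|\la r\ra^{\pm2}\varphi\|.
\end{align*}
In the fibers these are the norms of the Sobolev spaces $H^{\pm2}(\R^3_k)$. The functions $\E$ and $\chi$ are always evaluated at $q=P-k$, and $\zeta$ at $k$. For each $P$ we define $\W,\G:\mathcal F\to L^2(\R^3_k)$ by
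\begin{align*}
(\W u)(k):=\zeta\chi\,\la\Psi_q,a_ku\ra,\qquad(\G u)(k):=-\zeta\chi\,\widehat v(k)\la\Psi_q,u\ra.
\end{align*}
On the full space $\W^*=J_1\zeta\chi$, which is the usual identification operator of scattering theory, see \cite{DM}. The same map is the starting point of the analysis at large momentum in \cite{Sc}. For $||P|-P_c|\le2q_0$ the factor $\zeta$ can be omitted.

\begin{lem}
\label{Lem:W}
\begin{enumerate}
\item[(i)] $\W$ and $\la r\ra^n\G$, $n\in\mathbb N$, are smooth and compactly supported functions of $P$ with values in the bounded, respectively the compact, operators.
\item[(ii)] On the domain of $K$ we have
\begin{align}
\label{Eq:Intertwining}
\W K=\E\W+\G.
\end{align}
\item[(iii)] The operators $\mathcal S:=\W\W^*-\zeta^2\chi^2$, $(\nabla_P\W)\W^*-\zeta^2\chi\nabla\chi$ and $\G\W^*$ have integral kernels that are smooth and compactly supported in $(P,k,k')$.
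\end{enumerate}
\end{lem}
\begin{proof}
The map $q\mapsto\chi(q)(\N+1)^{\frac12}\Psi_q$ and the function $\zeta\widehat v$ are smooth with compact support. Together with the bound on $I$ and Rellich's theorem, this proves (i). Taking the inner product of \Eq{Eq:Pull} with $\Psi_{P-k}$ proves (ii) on a core.

For $|q|\le2q_0$ we have $H(q-k')+1-E(q)\ge\frac12$, and \Eq{Eq:Pull} shows that
\begin{align*}
a_{k'}\Psi_q=\widehat v(k')\big(H(q-k')+1-E(q)\big)^{-1}\Psi_q
\end{align*}
is smooth in $(q,k')$ for $k'\ne0$. Write $f_q:=\chi(q)\Psi_q$ and $q':=P-k'$. We have $\la\nabla f_q,f_q\ra=\chi\nabla\chi$, since $\Psi_q$ is real and normalized. By the commutation relations, the three kernels in (iii) are therefore $\zeta(k)\zeta(k')$ times
\begin{align*}
\la a_{k'}f_q,a_kf_{q'}\ra,\qquad\la a_{k'}\nabla f_q,a_kf_{q'}\ra,\qquad-\widehat v(k)\la a_{k'}f_q,f_{q'}\ra,
\end{align*}
and these are smooth.
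\end{proof}

Given a solution $\psi(s)$, we define the amplitude $\varphi(s):=\W\psi(s)$ and the source $g(s):=\G\psi(s)$. With $h_\eps:=\E(q)+V(X)$, \Eq{Eq:Intertwining} and \Eq{Eq:Commutator} yield
\begin{align}
\label{Eq:Amplitude}
i\eps\partial_s\varphi=h_\eps\varphi+g+i\eps F(X)\cdot(\nabla_P\W)\psi+O(\eps^2).
\end{align}
Note that $h_\eps$ commutes with $y$ and $k$. If $\vartheta\in\mathcal C$ vanishes near the origin, then $[h_\eps,\vartheta(\eps r)]=O(\eps)$ and $\|\vartheta(\eps r)g\|\le C\eps\|g\|_+$. Consequently
\begin{align}
\label{Eq:Lipschitz}
\Big|\frac{\dd}{\dd s}\big\la\varphi(s),\vartheta(\eps r)\varphi(s)\big\ra\Big|\le C_\vartheta.
\end{align}
The following Theorem, which is proven in Section \ref{Sec:Passage}, is the central step of our analysis.

\begin{thm}
\label{Th:Emission}
Let $|P_*|=P_c$ and $F(X_*)\cdot P_*>0$, and let $(X(s),Q(s))$ solve \Eq{Eq:Hamilton} with initial value $(X_*,0)$. Let $\psi(s)$ be a solution, such that $X$, $P$ and $K$ concentrate at $X_*$, $P_*$ and $0$ in $\psi(0)$, and $\eps r$ concentrates at $0$ in $\varphi(0)$. Then there is an $s_0>0$ with the following property. Every sequence $\eps\to0$ has a subsequence along which, for almost every $s\in(0,s_0)$,
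\begin{align*}
\psi(s)=J_1\varphi(s)+o(1),\qquad\|\varphi(s)\|\to1,
\end{align*}
and $X$, $q$, $Y$ and $k$ concentrate at $X(s)$, $Q(s)$, $X_*$ and $P_*$ in $\varphi(s)$.
\end{thm}

\section{Proof of Theorem \ref{Th:Main} and Theorem \ref{Th:Drift}}
\label{Sec:Proof}

\begin{proof}[Proof of Theorem \ref{Th:Main}]
It suffices to consider $V\in\mathcal C$. Indeed, let $\theta\in C_c^\infty$ be equal to one near $X([0,s])$, and let $\widetilde V\in\mathcal C$ coincide with $V$ on the support of $\theta$. If the Theorem holds for a solution $\psi$ with potential $\widetilde V$, then $\theta(X)\psi=\psi+o(1)$. Moreover $\theta(X)\psi$ satisfies the equation with potential $V$ up to the error $[p^2,\theta(X)]\psi$, which is $o(\eps)$ by Lemma \ref{Lem:Speed}(i). By Duhamel's formula the two evolutions differ by $o(1)$.

It also suffices to verify the conclusions along a subsequence of any given sequence $\eps\to0$. In the case of \Eq{Eq:Norm} this is because the assertion is equivalent to
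\begin{align*}
\inf_\Phi\Big(\|\psi(s)-J_n\Phi\|+\sum_A\la\Phi,\varrho(A-z_A)\Phi\ra\Big)\to0.
\end{align*}
Here $A$ runs through $\eps x,q,\eps y_j,k_j$, with claimed limits $z_A$, and $\Phi$ runs through the states with $|q|\le\frac12(|Q(s)|+P_c)$.

We now prove the conclusions for all $s\in[0,S]$ by induction on the number of emissions in $[0,S]$, simultaneously for all auxiliary Hilbert spaces. If there is none, we apply Lemma \ref{Lem:Adiabatic}. Otherwise let $s_1=\sigma_0<\sigma_1<\dots$ be the times in $[s_1,S]$ at which $X(\sigma_i)=Y_1$. At these times conservation of energy gives $E(Q(\sigma_i))+n(\sigma_i)=E(0)+1$, and therefore
\begin{align}
\label{Eq:Return}
n(\sigma_i)=1,\qquad Q(\sigma_i)=0.
\end{align}
Since $F(Y_1)\ne0$, there are only finitely many $\sigma_i$. We show successively that the assumptions of Theorem \ref{Th:Emission} hold at time $\sigma_i$, with $X_*=Y_1$ and $P_*=P_1$, and that the conclusions of Theorem \ref{Th:Main} hold up to the next such time.

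\emph{The first arrival.} Lemma \ref{Lem:Adiabatic} covers $s<s_1$. Applying Lemma \ref{Lem:Speed} from time $s$ on and letting $s\uparrow s_1$, we see that $X$, $P$ and $K$ concentrate at $Y_1$, $P_1$ and $0$ in $\psi(s_1)$. Let $0\le\vartheta\in\mathcal C$ vanish near the origin. For $s<s_1$ we have $\varphi(s)=\W\Pi\psi(s)+o(1)$, where $\W\Pi$ is a continuous and compactly supported function of $P$ of rank at most one. As $\vartheta(\eps r)\to0$ strongly, this gives $\vartheta(\eps r)\varphi(s)\to0$. By \Eq{Eq:Lipschitz} we can let $s\uparrow s_1$, and find that $\eps r$ concentrates at $0$ in $\varphi(s_1)$.

\emph{The departure.} Suppose that the assumptions of Theorem \ref{Th:Emission} hold at $\sigma_i$. Let $\sigma_i<s\le S$, with $s<\sigma_{i+1}$ if there is a further return. Along a subsequence there is an $s'\in(\sigma_i,s)$, as close to $\sigma_i$ as we like, such that $\psi(s')=IJ\varphi(s')+o(1)$. In $J\varphi(s')\in\mathcal H\otimes L^2(\R^3)$, the observables $X,P,H,Y,k$ concentrate at $X(s'),Q(s'),E(Q(s')),Y_1,P_1$. Let $\psi'$ be a solution with $\psi'(s')=J\varphi(s')+o(1)$. The induction hypothesis applies to $\psi'$ on $[s',s]$, with $L^2(\R^3)$ included in the auxiliary space. The trajectory avoids $Y_1$ on this interval, so Lemma \ref{Lem:Decoupling} yields, up to a phase,
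\begin{align*}
\psi(s)=I\psi'(s)+o(1).
\end{align*}
Since $XI=IX$ and $PI=I(P+k)$, we obtain the concentration of $X$ and $P$. That of $H$ follows from Lemma \ref{Lem:Speed}(ii). Finally, $IJ_{n-1}=J_n$, and the concentration of $Y$ and $k$ in $\psi'$ is preserved in time. This gives \Eq{Eq:Norm}.

\emph{A return.} Letting $s\uparrow\sigma_{i+1}$, Lemma \ref{Lem:Speed} and \Eq{Eq:Return} show that $X$, $P$ and $K$ concentrate at $Y_1$, $P_1$ and $0$ in $\psi(\sigma_{i+1})$. For $s$ slightly smaller than $\sigma_{i+1}$ we have $\psi(s)=\W^*\Phi_\eps+o(1)$, where $\eps r$ concentrates at $Y_1-X(s)$ in $\Phi_\eps$. Thus $\varphi(s)=(\zeta^2\chi^2+\mathcal S)\Phi_\eps+o(1)$, and $\vartheta(\eps r)\varphi(s)\to0$ if $s$ is close enough to $\sigma_{i+1}$. By \Eq{Eq:Lipschitz}, the assumptions of Theorem \ref{Th:Emission} hold at $\sigma_{i+1}$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Drift}]
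Let $X_Q(s)$ be the classical position for $V(X)=-F\cdot X$ and the initial value $(0,Q)$. The line $Q+sF$ meets the sphere of radius $P_c$ transversally at a time $s_1\le2P_c$. Afterwards $Q(s)=(s-s_j)F$ on $[s_j,s_{j+1})$, so all emissions are transversal, $s_{j+1}-s_j=P_c$ and
\begin{align*}
Y_{j+1}-Y_j=\int_0^{P_c}\nabla E(sF)\,\dd s=\big(E_*-E(0)\big)F=F.
\end{align*}
Hence $|X_Q(s)-sF/P_c|\le C/2$ for all $Q$ and $s$ and a suitable $C$. Moreover, $X_Q(s)$ is continuous in $Q$.

Let $U:=e^{-isH_\eps/\eps}$ and $\kappa\in\R^3$. A translation changes $H_\eps$ only by a constant. Therefore the unitary $B_\eps:=U^*e^{i\kappa\cdot X}Ue^{-i\kappa\cdot X}$ commutes with translations and has fibers $B_\eps(P)$. Set
\begin{align*}
\beta_\eps(P):=\big\|\big(B_\eps(P)-e^{i\kappa\cdot X_P(s)}\big)\Psi_P\big\|^2\le4.
\end{align*}
Fix a normalized $f\in C_c^\infty(\R^3)$ and let $\widehat\phi_{\eps,Q}(P):=\eps^{-\frac34}f(\eps^{-\frac12}(P-Q))$. Theorem \ref{Th:Main} applies to $J\phi_{\eps,Q}$ with $X_0=0$, and shows that $\int|\widehat\phi_{\eps,Q}|^2\beta_\eps\,\dd P\to0$ for every $|Q|<P_c$. Integrating over $Q$ in compact subsets of this ball, we find that $\beta_\eps\to0$ in measure. Since $e^{i\kappa\cdot X}\psi\to\psi$,
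\begin{align*}
\la U\psi,e^{i\kappa\cdot X}U\psi\ra=\la\psi,B_\eps e^{i\kappa\cdot X}\psi\ra\longrightarrow\int e^{i\kappa\cdot X_Q(s)}|\widehat\phi(Q)|^2\dd Q.
\end{align*}
Thus $\eps x$ converges in distribution to $X_Q(s)$, where $Q$ has the density $|\widehat\phi|^2$. The claim follows from $x/t=\eps x/s$.
\end{proof}

\section{Analysis of the Threshold}
\label{Sec:Threshold}

In this Section we work in a fixed fiber with $P_c\le|P|\le P_c+q_0$. Then $K=H(P)-E_*\ge0$ by (P1) and (P2).

\begin{thm}
\label{Th:Threshold}
There is a $0<\delta<q_0$ such that the following holds for $P_c\le|P|\le P_c+\delta$.
\begin{enumerate}
\item[(i)] $K$ has no eigenvalue in $[-2\delta,2\delta]$.
\item[(ii)] For real $f\in C_c^\infty((-2\delta,2\delta))$, the following operators are compact:
\begin{align}
\label{Eq:Compact}
(1-\W^*\W)f(K),\qquad(\nabla_P\W)f(K),\qquad f(K)\big(2p-\W^*(\nabla\E)\W\big)f(K).
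\end{align}
\item[(iii)] For every compact $Z\subseteq\{P_c<|P|\le P_c+\delta\}$ there are $\eta_0,C_0>0$, such that for all $P\in Z$, $|\lambda|\le\eta_0$ and $u\in D(K)$
\begin{align}
\label{Eq:Nonresonance}
\|\G u\|_+\le C_0\big\|(\W+\E^{-1}\G)u\big\|_-+C_0\|(K-\lambda)u\|.
\end{align}
\end{enumerate}
\end{thm}

Note that $\E^{-1}\in L^1+L^\infty$ and $H^2(\R^3)\subseteq L^\infty$. Hence multiplication by $\E^{-1}$ is bounded from $H^2$ to $H^{-2}$, and it depends continuously on $P$. We need two Lemmas. The first one combines an argument of M{\o}ller \cite{Mo} with a compactness argument familiar from the construction of ground states \cite{Ge}.

\begin{lem}
\label{Lem:M}
The kernel of $K$ is trivial, and $M:=K+\W^*\W$ is bounded from below by a positive constant, uniformly for $P_c\le|P|\le P_c+q_0$.
\end{lem}
\begin{proof}
Suppose that $Ku=0$ with $u\ne0$. By Lemma \ref{Lem:Basic}(iv) we may assume $u=|u|$, and then $\la\Psi_0,u\ra\ge\Psi_0^{(0)}u^{(0)}>0$. So the continuous function $\G u$ does not vanish at $q=0$. By \Eq{Eq:Intertwining}, $|\W u|=|\G u|/\E\ge c|q|^{-2}$ near $q=0$, which contradicts $\W u\in L^2$.

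By continuity it is enough to prove the second claim for fixed $P$. If it fails, there are states $u_n=\one(K\le1)u_n$ with $Ku_n\to0$ and $\W u_n\to0$. By the first claim, $u_n\to0$ weakly. By (P1) and (P2), the operators
\begin{align*}
B(k):=\big(H(q)-E(0)\big)^{-1}\big(1-\chi(q)^2|\Psi_q\ra\la\Psi_q|\big)
\end{align*}
are uniformly bounded and continuous in $k$. Lemma \ref{Lem:Basic}(i) shows that $B(k)\la p-k\ra$ is uniformly bounded as well, hence $\|B(k)\la p\ra^{-1}\|\le C\la k\ra^{-1}$. \Eq{Eq:Pull} gives
\begin{align*}
a_ku_n=\widehat v(k)B(k)u_n+B(k)a_kKu_n+\chi(q)\,(\W u_n)(k)\Psi_q.
\end{align*}
The last two terms tend to zero in $L^2(\R^3;\mathcal F)$, where we use Lemma \ref{Lem:Basic}(ii). The operator-valued function $\widehat v(k)B(k)\la p\ra^{-1}$ is square integrable in norm and continuous for $k\neq0$, so it can be approximated in $L^2$ by step functions. Furthermore, $\la p\ra u_n$ is bounded. For every $\beta>0$ there is therefore a projection $\pi$ of finite rank on $L^2(\R^3)$ with
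\begin{align*}
\limsup_{n\to\infty}\la u_n,\dd\Gamma(1-\pi)u_n\ra\le\beta.
\end{align*}
Since $\la u_n,\N u_n\ra$ is bounded, the sequence $u_n$ is precompact. This contradicts $\|u_n\|=1$.
\end{proof}

The monotonicity in $|P|$ used in the next proof is the mechanism behind the results of Polzer \cite{Po}, who obtains it from a renewal representation.

\begin{lem}
\label{Lem:Hardy}
For $|P|>P_c$, \Eq{Eq:Hardy} holds, and there is a constant $C_P$ such that for all $u$ in the form domain
\begin{align}
\label{Eq:Hardy_L1}
\int\widehat v(k)\,|u^{(1)}(k)|\,\dd k\le C_P\la u,Ku\ra^{\frac12}.
\end{align}
\end{lem}
\begin{proof}
Let $H^\Lambda(P)$ be the operator with coupling $\widehat v^\Lambda\in L^2$, and let $\overline H^\Lambda(P)$ be its compression to $\Omega^\perp$. For $\lambda$ below the spectrum of $H^\Lambda(P)$, the Schur complement formula reads
\begin{align}
\label{Eq:Schur}
\big\la\Omega,(H^\Lambda(P)-\lambda)^{-1}\Omega\big\ra^{-1}=|P|^2-\lambda-\int_0^\infty e^{\lambda t}\big\la v^\Lambda,e^{-t\overline H^\Lambda(P)}v^\Lambda\big\ra\dd t.
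\end{align}
We expand the last inner product in a Dyson series, whose $n$-th term is bounded by $C(Ct)^n/\sqrt{n!}$. By Wick's theorem it is a sum of integrals, over times $t_j\ge0$, of expressions
\begin{align*}
\int\exp\Big(-\sum_jt_j\Big[\Big(P-\sum_{i\in A_j}k_i\Big)^2+|A_j|\Big]\Big)\prod_i\widehat v^\Lambda(k_i)^2\dd k_i,
\end{align*}
where $A_j\ne\emptyset$ labels the phonons present during the $j$-th time interval. Now $\widehat v^\Lambda(k)^2$ is a positive multiple of $\int_{2/\Lambda^2}^\infty e^{-w|k|^2}\dd w$. For fixed $t_j$ and $w_i$, the integral over the momenta is Gaussian and equals $ce^{-c'|P|^2}$ with $c,c'\ge0$. Hence the integral in \Eq{Eq:Schur} is non-increasing in $|P|$.

For $\lambda<E_*$ and large $\Lambda$, \Eq{Eq:Schur} applies both at $P$ and at momenta of length $P_c$, and its left hand side is positive at the latter. It is therefore at least $|P|^2-P_c^2$ at $P$. The Cauchy-Schwarz inequality gives
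\begin{align*}
\big(|P|^2-P_c^2\big)|u^{(0)}|^2\le\la u,(H^\Lambda(P)-\lambda)u\ra,
\end{align*}
and \Eq{Eq:Hardy} follows as $\Lambda\to\infty$ and $\lambda\uparrow E_*$. Finally,
\begin{align*}
\int\widehat v\,|u^{(1)}|\,\dd k=(|P|^2-E_*)|u^{(0)}|-\la\Omega,K|u|\ra,
\end{align*}
and $|\la\Omega,K|u|\ra|^2\le\la\Omega,K\Omega\ra\la u,Ku\ra$ by $K\ge0$ and Lemma \ref{Lem:Basic}(iv). This proves \Eq{Eq:Hardy_L1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Threshold}]
(i) Suppose that no $\delta$ has this property. Then there are states $u_n$ with $K(P_n)u_n=\lambda_nu_n$, where $0\le\lambda_n\to0$ and $P_n$ converges to a point with $|P|=P_c$. By Lemma \ref{Lem:M}, $u_n\to0$ weakly, so $g_n:=\G u_n\to0$ in $C^1$. We have $(\E-\lambda_n)\W u_n=-g_n$ and $\W u_n\in L^2$. Hence $g_n$ vanishes on the set $\{\E=\lambda_n\}=\{|q|=\rho_n\}$, which is a sphere or a point. On the support of $g_n$,
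\begin{align*}
|g_n|\le\|\nabla g_n\|_\infty\big||q|-\rho_n\big|,\qquad|\E-\lambda_n|\ge c|q|\,\big||q|-\rho_n\big|.
\end{align*}
Since $|q|^{-1}$ is locally square integrable, $\W u_n\to0$. Thus $Mu_n\to0$, contradicting Lemma \ref{Lem:M}. In the following we decrease $\delta$, such that also $4\delta\le1$, $M\ge4\delta$, and $\E\ge4\delta$ for $|q|\ge q_0$.

(ii) We write $\equiv$ for equality up to a compact operator. By \Eq{Eq:Intertwining}, the relation $\W f(K)\equiv f(\E)\W$ holds for resolvents, and hence for all $f\in C_0(\R)$. For $f$ as in the statement let $B:=f(K)(1-\W^*\W)$. Then $\W B\equiv f(\E)(1-\chi^2)\W=0$ by Lemma \ref{Lem:W}. If $u_n\to0$ weakly, then
\begin{align*}
4\delta\|Bu_n\|\le\|MBu_n\|\le\|KBu_n\|+o(1)\le2\delta\|Bu_n\|+o(1).
\end{align*}
So $B$ and $B^*$ are compact. Consequently
\begin{align*}
(\nabla_P\W)f(K)\equiv(\nabla_P\W)\W^*\W f(K)\equiv\chi\nabla\chi\,f(\E)\W=0.
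\end{align*}
Differentiating \Eq{Eq:Intertwining} in $P$ gives
\begin{align*}
\W\,2p+(\nabla_P\W)K=(\nabla\E)\W+\E\nabla_P\W+\nabla_P\G,
\end{align*}
and therefore $\W\,2pf(K)\equiv(\nabla\E)\W f(K)$. Multiplying by $f(K)\W^*$ from the left proves the last claim in (ii).

(iii) We reduce the claim to the absence of a threshold resonance, in the sense of \cite{JK}, for an effective interaction. Let $|\lambda|\le2\delta$ and $b_\lambda:=(\E+\chi^2-\lambda)^{-1}\in\mathcal C$. By Lemma \ref{Lem:W}, $(M-\lambda)\W^*=\W^*b_\lambda^{-1}+\G^*+\W^*\mathcal S$, that is,
\begin{align}
\label{Eq:M_Inverse}
(M-\lambda)^{-1}\W^*=\W^*b_\lambda-(M-\lambda)^{-1}(\G^*+\W^*\mathcal S)b_\lambda.
\end{align}
The last term extends to a bounded operator from $H^{-2}$ to $\mathcal F$, and $\G\W^*$ has a smooth kernel. Therefore
\begin{align*}
T_\lambda:=\G(M-\lambda)^{-1}\W^*
\end{align*}
is bounded from $H^{-2}$ to $H^n$ for every $n$, continuously in $(P,\lambda)$, and its range consists of functions supported in $|q|\le2q_0$. Applying $\G$ to $u=(M-\lambda)^{-1}(\W^*\W u+(K-\lambda)u)$ gives
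\begin{align*}
(1+T_\lambda\E^{-1})\G u=T_\lambda(\W+\E^{-1}\G)u+\G(M-\lambda)^{-1}(K-\lambda)u.
\end{align*}
The operator $T_\lambda\E^{-1}$ is compact on $H^2$. By the Fredholm alternative and continuity, \Eq{Eq:Nonresonance} follows once we show that $1+T_0\E^{-1}$ is injective for $P\in Z$.

Let $g=-T_0\E^{-1}g$. Then $g\in C_c^\infty$, and $\varphi:=-g/\E\in L^1$ satisfies $T_0\varphi=g$. Define
\begin{align*}
\varphi_n:=\one(|q|>n^{-1})\varphi,\qquad u_n:=M^{-1}\W^*\varphi_n,\qquad d_n:=\varphi_n-\W u_n.
\end{align*}
Then $\varphi_n\to\varphi$ in $L^1\subseteq H^{-2}$, $\G u_n=T_0\varphi_n$ and $Ku_n=\W^*d_n$. Applying $\W$ to the last identity and using \Eq{Eq:Intertwining}, we find
\begin{align}
\label{Eq:d_n}
(\E+\W\W^*)d_n=\E\varphi_n+T_0\varphi_n=\one(|q|\le n^{-1})g+T_0(\varphi_n-\varphi).
\end{align}
The operator $\E+\W\W^*=b_0^{-1}+\mathcal S$ is a compact perturbation of an invertible operator. It is injective, since $\E>0$ almost everywhere, and hence invertible. Thus $d_n\to0$ in $L^2$. On the support of $\varphi_n$, \Eq{Eq:d_n} gives $d_n=b_0(T_0(\varphi_n-\varphi)-\mathcal Sd_n)$, which tends to zero uniformly. Consequently
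\begin{align*}
\la u_n,Ku_n\ra=\la\varphi_n,d_n\ra-\|d_n\|^2\to0.
\end{align*}
By \Eq{Eq:Hardy_L1}, $u_n^{(1)}\to0$ in $L^1_{\mathrm{loc}}$. On the other hand, \Eq{Eq:M_Inverse} shows that $u_n-\W^*b_0\varphi_n$ converges in $\mathcal F$, so $u_n^{(1)}-\chi b_0\Psi_q^{(0)}\varphi_n$ converges in $L^2$. Hence $\chi b_0\Psi_q^{(0)}\varphi\in L^2$, and as $\Psi_0^{(0)}>0$ we conclude that $\varphi\in L^2$. It follows that $u_n$ converges to a vector $u$ with $Ku=0$ and $\G u=g$. Lemma \ref{Lem:M} yields $g=0$.
\end{proof}

\section{Local Decay in the external Field}
\label{Sec:Decay}

We now turn Theorem \ref{Th:Threshold} into estimates on the evolution. We fix a point $X_*$, normalize $V(X_*)=0$, and set $\mathcal O:=\{P_c<|P|<P_c+\delta\}$.

Let us call $u$ a \emph{quasimode} at the energy $\omega\in[-1,1]$ if $\|(K_\eps-\omega)u\|\le\eps\|u\|$. Suppose that a bounded operator $B$ satisfies $\|Bu\|\le\beta\|u\|$ for all quasimodes with $|\omega|\le\eta/2$, where $4\eps\le\eta\le1$. Then
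\begin{align}
\label{Eq:Plancherel}
\int_0^{1/\eps}\big\|Be^{-itK_\eps}\psi\big\|^2\dd t\le C\eps^{-1}\beta^2\|\psi\|^2\qquad\text{for }\psi=\one(|K_\eps|\le\eta/4)\psi.
\end{align}
Indeed, let $\gamma$ be a Schwartz function with $|\gamma|\ge1$ on $[0,1]$ and $\widehat\gamma$ supported in $[-1,1]$. The Fourier transform in time of $\gamma(\eps t)e^{-itK_\eps}\psi$ is $\eps^{-1}\widehat\gamma((K_\eps-\omega)/\eps)\psi$. This is a quasimode at $\omega$, and it vanishes for $|\omega|>\eta/2$. So \Eq{Eq:Plancherel} follows from Plancherel's theorem.

\begin{lem}
\label{Lem:Freezing}
Let $A_1,A_2$ be bounded Lipschitz functions of $P$, such that
\begin{align*}
\|A_1(P)w\|\le\|A_2(P)w\|+C'\|(K(P)-\lambda)w\|
\end{align*}
for all $P$, $w\in D(K(P))$ and $|\lambda|\le\eta$. Let $\theta\in C_c^\infty$ be supported in $\{|V|\le\eta/2\}$. Then all quasimodes with $|\omega|\le\eta/2$ satisfy
\begin{align*}
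\|\theta(X)A_1u\|\le\|\theta(X)A_2u\|+C\sqrt\eps\,\|u\|.
\end{align*}
\end{lem}
\begin{proof}
The vector $w:=\theta(X)u$ satisfies $\|pw\|\le C\|u\|$ and $\|(K_\eps-\omega)w\|\le C\eps\|u\|$. Take a real $\tau\in C_c^\infty(\R^3)$ with $\int\tau^2=1$, and let $\tau_z(x):=\eps^{\frac34}\tau(\sqrt\eps(x-z))$. Let $\lambda_z$ be the point in $[-\eta,\eta]$ closest to $\omega-V(\eps z)$. On the support of $\tau_zw$ we have $|\omega-V(X)-\lambda_z|\le C\sqrt\eps$. Computing $[p^2,\tau_z]$, we therefore obtain
\begin{align*}
\int\|(K-\lambda_z)\tau_zw\|^2\dd z\le C\eps\|u\|^2.
\end{align*}
By Plancherel's theorem in $z$,
\begin{align*}
\int\|[\tau_z,A_j]w\|^2\dd z=\int|\widehat\tau(\kappa)|^2\big\|\big(A_j(P+\sqrt\eps\kappa)-A_j(P)\big)w\big\|^2\dd\kappa\le C\eps\|u\|^2.
\end{align*}
We apply the assumption to the fibers of $\tau_zw$ with $\lambda=\lambda_z$, and take the $L^2$ norm in $P$ and $z$. The claim follows, since $\int\tau_z^2\dd z=1$ and $[\theta(X),A_j]=O(\eps)$.
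\end{proof}

\begin{cor}
\label{Cor:Average}
Let $A$ be a continuous function on $\mathcal O$ with values in the compact operators. Let $\xi\in C_c^\infty(\mathcal O)$, and let $\theta\in C_c^\infty$ be supported in $\{|V|\le\delta\}$. Then every solution with energy $0$ satisfies
\begin{align*}
\int_0^1\|\theta(X)A\xi(P)\psi(s)\|^2\dd s\to0.
\end{align*}
\end{cor}
\begin{proof}
By uniform approximation we may assume that $A$ is smooth. For every $\beta>0$ there is a $C_\beta$, such that $\|A\xi w\|\le\beta\|w\|+C_\beta\|(K(P)-\lambda)w\|$ for all $P$ and $|\lambda|\le2\delta$. Otherwise there would be $P_n\in\mathrm{supp}\,\xi$ and states $w_n$ with $(K(P_n)-\lambda_n)w_n\to0$ and $\|A\xi w_n\|\ge\beta$. By compactness, a weak limit point of $w_n$ would be a non-zero eigenvector, contradicting Theorem \ref{Th:Threshold}(i). Lemma \ref{Lem:Freezing} and \Eq{Eq:Plancherel} now show that the limit superior of the integral is at most $C\beta^2$, with $C$ independent of $\beta$.
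\end{proof}

For the source $g$ we need a bound that is smaller by a factor $\eps$. We first collect estimates on the one-particle operator $h_\eps=\E(q)+V(\eps x)$. Let $\widetilde\chi\in C_c^\infty(\{|q|<3q_0\})$ be real and equal to one for $|q|\le2q_0$. Since $\nabla^2\E$ is invertible on its support, the semi-classical dispersive estimate applies, see \cite[Section 4]{KTZ} or \cite[Chapter 10]{Zw}. In our variables it states that for every $\theta\in C_c^\infty(\R^3)$ there are $s_d,C>0$, such that for small $\eps$
\begin{align*}
\big\|\theta(X)\widetilde\chi(q)e^{-ith_\eps}\widetilde\chi(q)\theta(X)\big\|_{L^1(\dd x)\to L^\infty(\dd x)}\le C\la t\ra^{-\frac32}\qquad\text{for }|t|\le s_d/\eps.
\end{align*}
We use it with $\theta=1$ on $\{|X-X_*|\le2\}$. For fixed $y$ with $|\eps y-X_*|\le1$, define on $L^2(\R^3_x)$
\begin{align*}
D_y(t):=\la x-y\ra^{-2}\widetilde\chi(q)e^{-ith_\eps}\widetilde\chi(q)\la x-y\ra^{-2},
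\end{align*}
and define $D_y^0(t)$ in the same way with $\E(q)$ in place of $h_\eps$. Then, for $|t|\le s_d/\eps$,
\begin{align}
\label{Eq:Dispersion}
\|D_y(t)\|\le C\la t\ra^{-\frac32},\qquad\|D_y(t)-D_y^0(t)\|\le C|t|\,|V(\eps y)|+C\eps\la t\ra^2.
\end{align}
The first bound holds because the weight $\la x-y\ra^{-2}$ is square integrable, and at most $\eps^2$ where $\theta(X)\ne1$. The second one follows from Duhamel's formula, $|V(\eps x)-V(\eps y)|\le C\eps|x-y|$ and the boundedness of $\nabla\E$. By stationary phase, $\|D_y^0(t)\|\le C\la t\ra^{-\frac32}$ for all $t$. Since $\E^{-1}$ is locally integrable, Abel summation gives
\begin{align}
\label{Eq:Zero_Energy}
\pm i\int_0^\infty D^0_y(\pm t)\dd t=\la x-y\ra^{-2}\widetilde\chi^2\E^{-1}\la x-y\ra^{-2},\qquad\text{and hence}\qquad\int_\R D_y^0(t)\dd t=0.
\end{align}
Finally, the $TT^*$ argument and the first bound in \Eq{Eq:Dispersion} show that
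\begin{align}
\label{Eq:Smoothing}
\int_0^{s_d/\eps}\big\|\la x-y\ra^{-2}\widetilde\chi(q)e^{-ith_\eps}\phi\big\|^2\dd t\le C\|\phi\|^2.
\end{align}

\begin{thm}
\label{Th:Decay}
For every $\xi\in C_c^\infty(\mathcal O)$ there are $\eta,C>0$ and a function $\theta\in C_c^\infty$, equal to one near $X_*$, such that for small $\eps$ and all $\psi=\one(|K_\eps|\le\eta/4)\psi$
\begin{align*}
\int_0^{1/\eps}\big\|\theta(Y)\xi(P)\G e^{-itK_\eps}\psi\big\|_+^2\dd t\le C\|\psi\|^2.
\end{align*}
\end{thm}
\begin{proof}
Let $\eta_0,C_0$ be the constants of Theorem \ref{Th:Threshold}(iii) for $Z=\mathrm{supp}\,\xi$. We will choose $\eta\le\min\{\eta_0,1\}$ below, and we take $\theta$ supported in $\{|V|\le\eta/2\}\cap\{|X-X_*|\le1\}$. Let $u$ be a normalized quasimode with $|\omega|\le\eta/2$, and set $\varphi:=\xi\W u$ and $g:=\xi\G u$. By \Eq{Eq:Plancherel} it suffices to show that $\|\theta(Y)g\|_+\le C\sqrt\eps$.

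We apply Lemma \ref{Lem:Freezing} to \Eq{Eq:Nonresonance}, with
\begin{align*}
A_1:=\xi\la r\ra^2\G,\qquad A_2:=C_0\xi\la r\ra^{-2}(\W+\E^{-1}\G).
\end{align*}
In order to see that $A_2$ is Lipschitz, write $\E^{-1}\G$ in the variable $q$. It is then a smooth function of $P$ with values in the operators from $\mathcal F$ to $L^{6/5}\subseteq H^{-1}$, and the substitution $q=P-k$ is Lipschitz in $P$ as a map from $H^{-1}$ to $H^{-2}$. This also shows that $\la r\ra A_2$ is bounded, as is $\la r\ra A_1$. Since $|\theta(X)-\theta(Y)|\le C\eps|r|$, we obtain
\begin{align}
\label{Eq:Decay_I}
\|\theta(Y)g\|_+\le C_0\big\|\theta(Y)(\varphi+\E^{-1}g)\big\|_-+C\sqrt\eps.
\end{align}

By \Eq{Eq:Intertwining} and \Eq{Eq:Commutator}, $(h_\eps-\omega)\varphi=-g+w$ with $\|w\|\le C\eps$. Let $\tau\in C_c^\infty([0,s_d))$ with $\tau(0)=1$, and define $R:=i\int_0^\infty\tau(\eps t)e^{-it(h_\eps-\omega)}\dd t$. Integrating by parts in $R(h_\eps-\omega)\varphi$, and using $\widetilde\chi\varphi=\varphi$ and $\widetilde\chi g=g$, we find
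\begin{align*}
\varphi+\E^{-1}g=\widetilde\chi(\E^{-1}-R)\widetilde\chi\,g+\widetilde\chi Rw-\eps\int_0^\infty\tau'(\eps t)\,\widetilde\chi e^{-it(h_\eps-\omega)}\varphi\,\dd t.
\end{align*}
All operators in this identity commute with $y$. After multiplication by $\theta(Y)$, the last two terms are $O(\sqrt\eps)$ in the norm $\|\cdot\|_-$, by \Eq{Eq:Smoothing} and the Cauchy-Schwarz inequality in $t$. By \Eq{Eq:Zero_Energy} and \Eq{Eq:Dispersion}, the first one is bounded by $\|\theta(Y)g\|_+$ times
\begin{align*}
\sup_{\eps y\in\mathrm{supp}\,\theta}\int_0^\infty\big\|D_y^0(t)-\tau(\eps t)e^{it\omega}D_y(t)\big\|\dd t\le C_1\big(L^{-\frac12}+\eta L^2+\eps L^3\big)
\end{align*}
for any $1\le L\le s_d/\eps$, where $C_1$ does not depend on $\eta$ or $\theta$. We choose first $L$ large, and then $\eta$ and $\eps$ small, such that this is at most $\frac1{2C_0}$. The corresponding term can then be absorbed in the left hand side of \Eq{Eq:Decay_I}.
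\end{proof}

\section{Passage through the Threshold}
\label{Sec:Passage}

In this Section we prove Theorem \ref{Th:Emission}. We normalize $V(X_*)=0$, so that $\psi(s)$ is a solution with energy $0$. By Lemma \ref{Lem:Speed} and $F(X_*)\cdot P_*>0$, there is an $0<s_0\le\min\{1,s_d\}$ with the following properties. For $0\le s\le s_0$ we have $|Q(s)|<q_0$, and $X$ and $K$ concentrate on fixed compact subsets of $\{|V|<\delta\}$ and $(-\delta,\delta)$. For every $s'>0$, the momentum $P$ concentrates on a fixed compact subset of $\mathcal O$ during $[s',s_0]$.

During $[s',s_0]$ we can therefore insert cut-offs $\theta(X)$, $\xi(P)$ and $f(K)$ as in Corollary \ref{Cor:Average} and Theorem \ref{Th:Threshold}, at the cost of errors $o(1)$. We apply Corollary \ref{Cor:Average} to $\la r\ra^2\G$ and to the operators in \Eq{Eq:Compact}, and let $s'\to0$. This yields
\begin{align}
\label{Eq:Average_I}
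\int_0^{s_0}\Big(\|g\|_++\|\psi-\W^*\varphi\|+\|(\nabla_P\W)\psi\|\Big)\dd s\to0.
\end{align}
For $\theta\in\mathcal C$, the operators $\W$ and $\xi f(K)$ commute with $\nabla\theta(X)$ up to $o(1)$. The third operator in \Eq{Eq:Compact} therefore gives
\begin{align}
\label{Eq:Average_II}
\int_0^{s_0}\Big|\big\la\psi,\nabla\theta(X)\cdot2p\,\psi\big\ra-\big\la\varphi,\nabla\theta(X)\cdot\nabla\E(q)\varphi\big\ra\Big|\dd s\to0.
\end{align}
We pass to a subsequence along which the integrand in \Eq{Eq:Average_I} tends to zero for almost every $s\in(0,s_0)$, and call these times \emph{regular}. At regular times $\|\varphi\|^2=\la\psi,\W^*\varphi\ra\to1$. Our first Lemma shows that the phonon stays at the point of emission.

\begin{lem}
\label{Lem:Immobile}
At every regular time, $Y$ concentrates at $X_*$ in $\varphi(s)$.
\end{lem}
\begin{proof}
Let $\theta\in C_c^\infty$ with $0\le\theta\le1$ and $\theta(X_*)=1$, and consider
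\begin{align*}
m(s):=\big\la\psi,\theta(X)\psi\big\ra+\big\la\varphi,\big(\theta(Y)-\theta(X)\big)\varphi\big\ra.
\end{align*}
By the assumptions of Theorem \ref{Th:Emission}, $m(0)\to1$. The point of this definition is that $\|(\theta(Y)-\theta(X))g\|\le C\eps\|g\|_+$. Hence \Eq{Eq:Amplitude} gives
\begin{align*}
m'(s)=\big\la\psi,\nabla\theta(X)\cdot2p\,\psi\big\ra-\big\la\varphi,\nabla\theta(X)\cdot\nabla\E(q)\varphi\big\ra+O\big(\|g\|_++\|(\nabla_P\W)\psi\|+\eps\big).
\end{align*}
By \Eq{Eq:Average_I} and \Eq{Eq:Average_II}, $m(s)\to1$ for all $s\le s_0$. At regular times it follows that
\begin{align*}
\la\varphi,\theta(Y)\varphi\ra=m(s)-\la\psi,\theta(X)(\psi-\W^*\varphi)\ra+O(\eps)\to1.
\end{align*}
This proves the claim, since $\|\varphi\|\to1$ and the support of $\theta$ can be arbitrarily small.
\end{proof}

The second Lemma shows that the phonon does not hold the polaron back.

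\begin{lem}
\label{Lem:Free}
For regular times $s'<s''$ we have $\varphi(s'')=e^{-i(s''-s')h_\eps/\eps}\varphi(s')+o(1)$.
\end{lem}
\begin{proof}
Let $\xi\in C_c^\infty(\mathcal O)$ be equal to one near the set on which $P$ concentrates during $[s',s'']$. The function $\xi(P)\varphi$ satisfies \Eq{Eq:Amplitude} with $\xi g$ and $\xi\W$ in place of $g$ and $\W$. By \Eq{Eq:Average_I} and the choice of $\xi$, we have $\int_{s'}^{s''}\|\nabla_P(\xi\W)\psi\|\dd s\to0$. Let $\beta>0$ be so small that the function $\theta$ from Theorem \ref{Th:Decay} equals one on $\{|Y-X_*|\le\beta\}$, and define
\begin{align*}
G(t):=\one(s'\le\eps t\le s'')\,\one(|Y-X_*|\le\beta)\,\xi(P)g(\eps t).
\end{align*}
By Lemma \ref{Lem:Immobile}, the cut-off in $Y$ changes $\varphi(s')$ and $\varphi(s'')$ by $o(1)$, and it commutes with $h_\eps$. Duhamel's formula therefore yields
\begin{align}
\label{Eq:Duhamel}
\big\|\varphi(s'')-e^{-i(s''-s')h_\eps/\eps}\varphi(s')\big\|^2=\iint\big\la G(t),e^{-i\tau h_\eps}G(t-\tau)\big\ra\,\dd\tau\,\dd t+o(1).
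\end{align}

Theorem \ref{Th:Decay} gives $\int\|G\|_+^2\dd t\le C$, with $C$ independent of $\beta$. We also apply it to $K_\eps\psi(0)$, whose norm tends to zero. This shows that $\int\|\partial_tG\|_+^2\dd t\to0$, where the integral extends over the open interval $(s'/\eps,s''/\eps)$. As the length of this interval diverges, the one-dimensional Sobolev inequality gives $\sup_t\|G(t)\|_+\to0$. Consequently, for every fixed $L\ge1$,
\begin{align}
\label{Eq:Slow}
\sup_{|\tau|\le L}\int_\R\|G(t-\tau)-G(t)\|_+^2\dd t\to0.
\end{align}

In \Eq{Eq:Duhamel} only $|\tau|\le s_d/\eps$ contributes, and $G=\widetilde\chi(q)G$. By \Eq{Eq:Dispersion}, the region $|\tau|>L$ contributes at most $CL^{-\frac12}$. For $|\tau|\le L$ we replace $h_\eps$ by $\E(q)$, with an error $C\beta L^2+o(1)$ by \Eq{Eq:Dispersion}. We then replace $G(t-\tau)$ by $G(t)$, with an error $o(1)$ by \Eq{Eq:Slow}. The remaining term is bounded by
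\begin{align*}
\Big\|\int_{-L}^LD^0_y(\tau)\dd\tau\Big\|\int\|G(t)\|_+^2\dd t\le CL^{-\frac12},
\end{align*}
where we have used the second identity in \Eq{Eq:Zero_Energy}. The limit superior of \Eq{Eq:Duhamel} is thus at most $C(L^{-\frac12}+\beta L^2)$. We let $\beta\to0$, and then $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Emission}]
Consider the observable
\begin{align*}
A(s):=\varrho(X-X(s))+\varrho(q-Q(s))+\varrho(k-P_*).
\end{align*}
Since $|Q(s)|<q_0$, the curve $(X(s),Q(s))$ is a trajectory of the classical Hamiltonian $\E+V$. For a normalized solution of $i\eps\partial_s\phi=h_\eps\phi$, the computation in the proof of Lemma \ref{Lem:Adiabatic} gives $\frac{\dd}{\dd s}\la\phi,A\phi\ra\le C\la\phi,A\phi\ra+C\eps$. By Lemma \ref{Lem:Free}, we obtain for regular times $s'<s$
\begin{align}
\label{Eq:Gronwall}
\la\varphi(s),A(s)\varphi(s)\ra\le C\la\varphi(s'),A(s')\varphi(s')\ra+o(1),
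\end{align}
where $C$ does not depend on $s'$.

By Lemma \ref{Lem:Speed}, $X$ and $P$ concentrate within distance $Cs'$ of $X_*$ and $P_*$ in $\psi(s')$, and hence in $\varphi(s')$. Moreover, $K\psi=-V(X)\psi+o(1)$, so \Eq{Eq:Intertwining} gives
\begin{align*}
\|\E(q)\varphi(s')\|\le C\|K\psi(s')\|+\|g(s')\|\le Cs'+o(1).
\end{align*}
Since $\varrho(q)\le C\E(q)$ and $k=P-q$, the right hand side of \Eq{Eq:Gronwall} is at most $Cs'+o(1)$. We let $s'\to0$ through regular times, and conclude that $X$, $q$ and $k$ concentrate at $X(s)$, $Q(s)$ and $P_*$ in $\varphi(s)$. The concentration of $Y$ is Lemma \ref{Lem:Immobile}. Finally, $\zeta\chi=1$ near the limiting values of $k$ and $q$, and therefore $\psi(s)=\W^*\varphi(s)+o(1)=J_1\varphi(s)+o(1)$.
\end{proof}

\appendix
\section{Properties of the Fr\"ohlich Hamiltonian}
\label{App}

\begin{proof}[Proof of Lemma \ref{Lem:Basic}]
(i) We use the commutator argument of Lieb and Yamazaki \cite{LY}. If $w=w_0+\nabla\cdot w_1$ with $w_0,w_1\in L^2$, then $a(w_x)=a(w_{0,x})-[\nabla_x,a(w_{1,x})]$, and hence
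\begin{align}
\label{Eq:LY}
|\la u,a(w_x)u'\ra|\le\|w_0\|\,\|u\|\,\|u'\|_{\mathcal Q}+C\|w_1\|\,\|u\|_{\mathcal Q}\|u'\|_{\mathcal Q}.
\end{align}
The same bound holds in every fiber. For $w=v$ we can make $\|w_1\|$ arbitrarily small, by including only large momenta in $w_1$. For $w=v-v^\Lambda$ we can make both norms tend to zero as $\Lambda\to\infty$.

(ii) Let $m:=\min\{\N+1,n_0\}^j$ with $j\ge0$. Conjugation by $m$ only multiplies $a(v_x)$ and $a^*(v_x)$ by functions of $\N$ that are bounded by $2^j$. By \Eq{Eq:LY} there is a $c_j$, independent of $n_0$, such that $\frac12\|mu\|_{\mathcal Q}^2\le\mathrm{Re}\la mu,m(H_\eps+c_j)u\ra$ for $u\in D(H)$. Letting $n_0\to\infty$ gives
\begin{align*}
\|(\N+1)^ju\|_{\mathcal Q}\le2\|(\N+1)^j(H_\eps+c_j)u\|.
\end{align*}
The claim follows by induction in steps of $\frac12$. The argument for $H(P)$ is identical.

(iii) By (ii), $\|a_ku\|_{\mathcal Q}$ and $\|a_kH(P)u\|$ are locally square integrable in $k$. We evaluate the form of $H(P)$ on $u$ and $a^*(f)w$, where $\widehat f\in C_c^\infty$ and $w$ has finitely many components with compact support. The commutation relations then give \Eq{Eq:Pull} in the sense of forms, and hence as stated.

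(iv) In momentum space $p^2+\N$ is a multiplication operator and $\widehat v>0$, which gives the inequality. Let $u=|u|$ be an eigenvector, and let $n$ be minimal with $u^{(n)}\ne0$. If $n\ge1$, the eigenvalue equation in the sector with $n-1$ phonons reads $a(v)u^{(n)}=0$. This is impossible, since $\widehat v>0$ and $u^{(n)}\ge0$.

(v) Let $u$ be orthogonal to the range of $H_\eps\pm i$ on the stated domain. For $\theta\in C_c^\infty$ and $w\in D(H)$ we then have $|\la\theta(x)u,Hw\ra|\le C\|w\|_{\mathcal Q}$, so $\theta(x)u$ lies in the form domain. Let $\theta_R(x):=\theta(x/R)$, with $\theta$ real and equal to one near the origin, and test the equation for $u$ with $\theta_R^2u$. Since $V$ grows at most linearly, the real part gives $\|p\,\theta_Ru\|^2\le CR\|u\|^2$. The imaginary part gives
\begin{align*}
\|\theta_Ru\|^2\le CR^{-1}\|u\|\,\|p\,\theta_Ru\|\le CR^{-\frac12}\|u\|^2.
\end{align*}
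Letting $R\to\infty$ shows that $u=0$.
\end{proof}

\end{document}
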